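\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{estimate}[thm]{Estimate}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[One-variable vector fields: the full range]{The full range of $L^p$ estimates for the Hilbert transform and the maximal function along a one-variable vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bateman and Thiele proved that the Hilbert transform along a measurable planar vector field depending on one variable is bounded on $L^p$ for $3/2<p<\infty$. We extend this to the optimal range $1<p<\infty$. We also prove that the maximal function along such a field is bounded on $L^p$ for every $p>1$, which answers a question of Guo, Hickman, Lie and Roos.
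\end{abstract}

\maketitle

\section{Introduction}

For a measurable map $v\colon\R^2\to\R^2\setminus\{0\}$, consider the operators
\begin{align*}
H_vf(x,y)&=\mathrm{p.v.}\int f\big((x,y)-tv(x,y)\big)\,\frac{dt}t,\\
M_vf(x,y)&=\sup_{r>0}\frac1{2r}\int_{-r}^r\big|f\big((x,y)-tv(x,y)\big)\big|\,dt .
\end{align*}
We call $v$ a \emph{one-variable} field if it is a measurable function of $x$ alone. Our main result is the following.

\begin{thm}\label{main}
For every $1<p<\infty$ there is a constant $C_p$ such that
\[
\|H_vf\|_p\le C_p\|f\|_p
\]
for all non-vanishing one-variable fields $v$ and all Schwartz functions $f$.
\end{thm}

The proof goes through the corresponding statement for the maximal function.

\begin{thm}\label{maximal}
For every $1<p\le\infty$ there is a constant $C_p$ such that
\[
\|M_vf\|_p\le C_p\|f\|_p
\]
for all non-vanishing one-variable fields $v$ and all $f\in L^p(\R^2)$.
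\end{thm}

Constant fields show that neither range can be enlarged. By the usual density argument, Theorem \ref{maximal} implies that the averages of $f\in L^p_{\rm loc}$, $p>1$, over shrinking segments in the direction of $v$ converge to $f$ almost everywhere.

Theorem \ref{main} for $3/2<p<\infty$ is \cite[Theorem 1]{BT}, and $M_v$ is trivially bounded on $L^\infty$. It therefore suffices to prove both theorems for $1<p<2$. On vertical lines where $v$ is vertical, the classical one-dimensional estimates apply. Elsewhere we may divide $v$ by its first component, which changes at most the sign of $H_vf$. So from now on
\[
v(x,y)=(1,u(x))
\]
with $u\colon\R\to\R$ measurable.

\subsection{Remarks and related work}

For $p=2$, Theorem \ref{main} is equivalent to the $L^2$ bound for the Carleson operator; see \cite{BT}. Under additional hypotheses on $u$, one-variable fields were studied by Carbery, Seeger, Wainger and Wright \cite{CSWW}. Building on work of Lacey and Li \cite{LL1,LL2}, Bateman \cite{B2} proved the estimate of Theorem \ref{main} for all $1<p<\infty$ when $\widehat f$ is supported in a single band $|\eta|\sim2^k$. Bateman and Thiele \cite{BT} recombined the bands for $p>3/2$. They also observed that $p>4/3$ suffices for elementary tensors, and that an unproved covering lemma would give $p>4/3$ in general.

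Guo \cite{G} extended the range $p>3/2$ to fields constant along Lipschitz curves. Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} showed, for fields Lipschitz in $y$, that a single band estimate in $L^{p_0}$ with $1<p_0<2$ implies bounds for $p>1+1/(3-p_0)$. This again stops at $3/2$, and we know of no earlier result below that exponent for general $f$ and $u$.

The question of $L^p$ bounds for $M_v$ with a one-variable field is Open Problem~1 in \cite{GHLR}. Bateman \cite{B1,B3} treated related maximal operators over rectangles of fixed width that satisfy a density condition. For Lipschitz fields of two variables, the corresponding questions are the conjectures of Stein and Zygmund; see the survey \cite{DP}. An $L^2$ bound that settles Stein's conjecture appears in the recent preprint \cite{O}. We neither use nor recover that result.

As in \cite{BT}, we rely on the fact that our operators commute with translations in $y$. There, a covering lemma produces one exceptional set that serves for all bands. We use no covering lemma. Instead we majorize the indicator function of a level set of the maximal function by a smooth function $\Theta$ of the averages, and apply the heat flow in $y$. This writes $\int\Theta$ as an integral, over all bands, of a quadratic expression, and the bands can then be estimated separately. The Hessian of $\Theta$ is not bounded uniformly in the number of scales. However, on each line it is large only on an exponentially small set, and in each band only polynomially many slopes matter.

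Several ingredients have well-known sources. The passage to a dyadic model is Petermichl's \cite{P}. The heat flow identity is a variant of Stein's proof of the Littlewood--Paley inequality for $p\le2$ \cite[Chapter IV]{S}. The convexity in Lemma \ref{convex} is the one behind the tensorization inequalities of \cite{LO}. Sorting frequencies by the size of local coefficients, and paying for their number by exponential estimates, goes back to Carleson \cite{C}; see \cite{DD} for a directional use of such estimates. Lemma \ref{select} is a relative of the energy lemma of Lacey and Thiele \cite{LT}, and Lemma \ref{line} is a variant of the good-$\lambda$ inequality of \cite{CWW}. Apart from \cite{BT} for $p\ge2$, we quote only textbook facts about interpolation, Littlewood--Paley theory and dyadic martingales.

Section \ref{reduction} reduces both theorems to Proposition \ref{band}, which concerns one band. Section \ref{construction} constructs the relevant sets of slopes. Section \ref{outline} derives the proposition from two estimates, and these are proved in Section \ref{proofs}.

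We fix $1<p<2$. The constants implied by $\lesssim$, as well as $c$ and $C$, depend only on $p$. We write $\av\phi_I$ for the average of $\phi$ over $I$, and $\widehat\phi$ for the unitary Fourier transform in $y$.

\section{Reduction to a single frequency band}\label{reduction}

\subsection{The dyadic model}

Fix $N\ge1$. Let $\cD$ be the set of dyadic subintervals of $[0,1)$ of length greater than $2^{-N}$. Let $I_n(x)$ be the dyadic interval of length $2^{-n}$ that contains $x$, and let $I_-$ and $I_+$ be the left and right halves of $I$. Put $h_I=\one_{I_+}-\one_{I_-}$ and $r_I=h_{I_+}-h_{I_-}$. For a function $f$ on $[0,1)\times\R$ and a slope $a\in\R$ define
\[
f_{I,a}(x,y)=\frac1{|I|}\int_If\big(t,y+a(t-x)\big)\,dt,
\qquad
\Delta_{I,a}f=\tfrac12\big(f_{I_+,a}-f_{I_-,a}\big).
\]
These functions are constant along lines of slope $a$. For such a function the $L^2(dy)$ norm does not depend on $x$, and we denote it by $\|\cdot\|$.

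An omitted slope always means $a=u(x)$. Thus $f_I(x,y)=f_{I,u(x)}(x,y)$, and likewise for $\Delta_If$. We also abbreviate $f_n(x,y)=f_{I_n(x)}(x,y)$. The model operators are
\[
Mf=\max_{0\le n\le N}|f|_n,\qquad Sf(x,y)=\sum_{I\in\cD}r_I(x)\,\Delta_If(x,y).
\]

\begin{thm}\label{model}
We have $\|Mf\|_p+\|Sf\|_p\lesssim\|f\|_p$ on $[0,1)\times\R$, uniformly in $N$ and $u$.
\end{thm}

We first check that this implies Theorems \ref{main} and \ref{maximal}. An affine change of the variable $x$ only replaces $u$ by another measurable function. Hence Theorem \ref{model} holds on $\R^2$ for the operators formed with any dyadic grid and any finite range of scales. Every interval lies in an interval of comparable length from one of three fixed grids. Theorem \ref{maximal} now follows by monotone convergence.

For Theorem \ref{main}, take the intervals $\alpha+\rho2^j[k,k+1)$ with $-n\le j<n$ and $k\in\mathbb Z$. Average the corresponding operator $S$ over $\alpha\in[0,\rho2^n)$, and integrate over $\rho\in[1,2)$ against $d\rho/\rho$. With $\kappa(z)=\int r_{[0,1)}(t+z)h_{[0,1)}(t)\,dt$, the result is
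\[
\int K_n(z)f(x-z,y-u(x)z)\,dz,\qquad
K_n(z)=\int_{2^{-n}}^{2^n}\kappa\Big(\frac z\ell\Big)\frac{d\ell}{\ell^2}.
\]
The function $\kappa$ is odd, bounded and supported in $[-1,1]$, and $\int_0^1\kappa=\frac18$. So $zK_n(z)=\int_{2^{-n}|z|}^{2^n|z|}\kappa$ is even and converges boundedly to $\frac18$ for $z\ne0$. For Schwartz $f$ the displayed integral therefore tends to $\frac18H_vf$ at every point, and Fatou's lemma gives Theorem \ref{main}.

\subsection{A smooth majorant}

For $z\ge0$ let
\[
b(z)=z+z^2+\dots+z^{N+1}.
\]
This function is convex, and $b'\ge1$. Comparing coefficients gives
\begin{equation}\label{bder}
b^{(i)}\le i!\,(1+b)^{i+1}\qquad(i\ge1),
\end{equation}
uniformly in $N$. For $z=(z_0,\dots,z_N)\in[0,\infty)^{N+1}$ put
\[
Q(z)=b(z_N)^2+\sum_{n<N}\big(b(z_{n+1})-b(z_n)\big)^2,\qquad
\Theta(z)=1-(1-Q(z))_+^3 .
\]
By Cauchy--Schwarz $b(z_n)^2\le(N+1)Q(z)$, while $b(1)=N+1$. Hence
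\begin{equation}\label{barrier}
Q(z)<1\quad\Longrightarrow\quad\max_nz_n<1 .
\end{equation}
So $\Theta$ is a nonnegative $C^2$ function that equals $1$ when $\max_nz_n\ge1$. It vanishes at the origin together with its gradient. We write $\nabla^2\Theta(z)[\gamma]$ for its second derivative in the direction $\gamma\in\R^{N+1}$.

\begin{lemma}\label{hessian}
With $\beta_n=1+b(z_n)$,
\[
\nabla^2\Theta(z)[\gamma]\le C\one_{Q(z)<1}\Big(\gamma_N^2+\sum_{n<N}\beta_n^6\big[(\gamma_{n+1}-\gamma_n)^2+\gamma_n^2(z_{n+1}-z_n)^2\big]\Big).
\]
\end{lemma}

\begin{proof}
The function $q\mapsto1-(1-q)_+^3$ is concave, so $\nabla^2\Theta[\gamma]\le3\cdot\one_{Q<1}|\nabla^2Q[\gamma]|$. Assume $Q<1$. Then $b(z_N)\le1$, and by \eqref{bder} the term $b(z_N)^2$ contributes $O(\gamma_N^2)$.

Let $\delta$ denote the difference between the values at $n+1$ and at $n$. The $n$-th term of $Q$ contributes
\[
2\big(\delta(b'(z)\gamma)\big)^2+2\,\delta(b(z))\,\delta(b''(z)\gamma^2).
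\]
Since $|\delta(b(z))|\le1$, \eqref{bder} gives $b^{(i)}\lesssim\beta_n^{i+1}$ between $z_n$ and $z_{n+1}$, for $i=1,2,3$. Therefore
\begin{align*}
|\delta(b(z))|&\lesssim\min(1,\beta_n^2|\delta z|),\\
|\delta(b'(z)\gamma)|&\lesssim\beta_n^2|\delta\gamma|+\beta_n^3|\gamma_n||\delta z|,\\
|\delta(b''(z)\gamma^2)|&\lesssim\beta_n^3\big(|\delta\gamma|^2+|\gamma_n||\delta\gamma|\big)+\beta_n^4\gamma_n^2|\delta z| .
\end{align*}
The contribution is thus $\lesssim\beta_n^6(|\delta\gamma|^2+\gamma_n^2|\delta z|^2)$.
\end{proof}

\subsection{The single band estimate}

Define
\begin{gather*}
E(g,X)=g^2(1+X)^{p-2},\qquad\chi(z)=\min\big(1,(2-z)_+\big),\\
\|\phi\|_\cH^2=\int\big(|\eta|^{-1}+\eta^4\big)|\widehat\phi(\eta)|^2\,d\eta .
\end{gather*}
The norm $\|\phi\|_\cH$ dominates $\|\phi\|_2$, $\|\phi'\|_2$ and $\|\phi''\|_2$. Given real functions $g$ and $X\ge0$ on $[0,1)\times\R$, put $Q_X=Q(X_0,\dots,X_N)$ and define the $\R^2$-valued functions
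\[
V_{I,a}=\chi(X_{I,a})\big(\Delta_{I,a}g,\ g_{I,a}\,\Delta_{I,a}X\big).
\]

\begin{prop}\label{band}
Let $A\ge10$ and $L=\log A$. Let $g$ and $X$ be real Borel functions on $[0,1)\times\R$, smooth in $y$, with $0\le X\le A$ and $|\partial_yX|\le A$. Suppose that
\[
W(t)=\int E\big(g(t,y),X(t,y)\big)\,dy+A^{-1}\|g(t,\cdot)\|_\cH^2
\]
is integrable on $[0,1)$. Then, uniformly in $N$ and $u$,
\begin{align}
\iint\Big|\sum_{I\in\cD}r_I(x)\chi(X_I)\Delta_Ig\Big|^2dy\,dx&\lesssim L^2\int_0^1W,\label{bandS}\\
\iint_{Q_X<1}\Big(g_N^2+\sum_{I\in\cD}\one_I(x)(1+b(X_I))^6|V_I|^2\Big)dy\,dx&\lesssim L^8\int_0^1W.\label{bandM}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{model} from Proposition \ref{band}]
Let $P_s$ be convolution in $y$ with the Gaussian of variance $s^2$, so that $\partial_sP_s=s\partial_y^2P_s$. Suppose that $\Phi$ is a $C^2$ function on $[0,\infty)^d$ with bounded Hessian, and that $\Phi(0)=0$ and $\nabla\Phi(0)=0$. Let $Z\in L^1\cap L^\infty(\R;[0,\infty)^d)$. Differentiating $\int\Phi(P_sZ)\,dy$ in $s$ and integrating by parts gives
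\begin{equation}\label{heat}
\int\Phi(Z)\,dy=\int_0^\infty\!\!\int\nabla^2\Phi(P_sZ)[s\partial_yP_sZ]\,dy\,\frac{ds}s .
\end{equation}

Let $F\subset[0,1)\times\R$ be a Borel set of finite measure and let $\lambda>0$. Put
\[
w=\lambda^{-1}\one_F,\qquad A=\max(10,\lambda^{-1}),\qquad X^s=P_sw,\qquad g^s=s\partial_yP_sw .
\]
Then $0\le X^s\le A$ and $|s\partial_yX^s|\le A$. Apply the proposition to $g^s(t,sy)$ and $X^s(t,sy)$ with the slope function $u/s$, and undo the dilation. This shows that \eqref{bandS} and \eqref{bandM} hold for $g^s$, $X^s$ and $u$, with $W$ replaced by
\[
W^s(t)=\int E(g^s,X^s)\,dy+A^{-1}\int\big(|s\eta|^{-1}+|s\eta|^4\big)|\widehat{g^s}(t,\eta)|^2\,d\eta .
\]
We treat the first term by \eqref{heat} with $\Phi(z)=(1+z)^p-1-pz\le z^p$, and the second by Plancherel's theorem. The result is
\begin{equation}\label{energy}
\int_0^\infty\!\!\int_0^1W^s(t)\,dt\,\frac{ds}s\lesssim\|w\|_p^p+A^{-1}\|w\|_2^2\lesssim\lambda^{-p}|F| .
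\end{equation}

Now fix $x$ and apply \eqref{heat} with $\Phi=\Theta$ and $Z=(w_n(x,\cdot))_{n=0}^N$. Since $u$ does not depend on $y$, we have $P_sZ=(X^s_n)_n$ and $s\partial_yP_sZ=(g^s_n)_n$. On $\{Q_{X^s}<1\}$ we have $\chi(X^s_n)=1$ by \eqref{barrier}, so the square bracket in Lemma \ref{hessian} equals $|V_{I_n(x)}|^2$. Integrating in $x$ and using \eqref{bandM} and \eqref{energy}, we obtain
\[
|\{M\one_F\ge\lambda\}|\le\iint\Theta(w_0,\dots,w_N)\,dy\,dx\lesssim L^8\lambda^{-p}|F| .
\]
The factor $L^8$ can be removed: it is constant for $\lambda\ge1/10$, and for smaller $\lambda$ we use the same inequality with a smaller exponent. Thus $M$ is of restricted weak type for every exponent in $(1,2)$. By the Marcinkiewicz theorem in the form of \cite[Chapter V, \S3]{SW}, it is bounded on $L^p$.

To treat $S$, let $\cG f=(\int_0^\infty|s\partial_yP_sf|^2\,ds/s)^{1/2}$. Then $\|\cG f\|_p\sim\|f\|_p$ by Littlewood--Paley theory, and $(\cG Sw)^2=\int_0^\infty|Sg^s|^2\,ds/s$. Let $\Omega$ be the set where the vertical Hardy--Littlewood maximal function of $Mw$ exceeds $1$. The bound just proved gives $|\Omega|\lesssim\lambda^{-p}|F|$. Outside $\Omega$ we have $X^s_n\le1$ for all $s$ and $n$, so $Sg^s$ coincides there with the sum in \eqref{bandS}. Hence
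\[
|\{\cG S\one_F>\lambda\}|\le|\Omega|+\iint_{\Omega^c}(\cG Sw)^2\lesssim L^2\lambda^{-p}|F| .
\]
Interpolating as before, we find that $\cG S$, and therefore $S$, is bounded on $L^p$.
\end{proof}

\section{Construction of the sets of slopes}\label{construction}

For the rest of the paper, $A$, $g$, $X$ and $W$ are as in Proposition \ref{band}. Let
\[
\cE(I,a)=\int E(g_{I,a},X_{I,a})\,dy .
\]

\begin{lemma}\label{convex}
For every dyadic interval $I\subset[0,1)$ and every $a\in\R$,
\begin{gather}
\|V_{I,a}\|^2\lesssim\tfrac12\big(\cE(I_+,a)+\cE(I_-,a)\big)-\cE(I,a),\label{defect}\\
\cE(I,a)\le\min\big(\|g_{I,a}\|^2,\ \av{W^{1/p}}_I^p\big).\label{jensen}
\end{gather}
\end{lemma}

\begin{proof}
Put $Y=1+X$. The second derivative of $E$ in the direction $(\dot g,\dot X)$ is
\[
Y^{p-2}\big(2\dot g^2-4(2-p)\dot gz+(2-p)(3-p)z^2\big),\qquad z=g\dot X/Y .
\]
The quadratic form in $(\dot g,z)$ is positive definite because $1<p<2$. In particular $E$ is convex. Now take $(\dot g,\dot X)=(\Delta_{I,a}g,\Delta_{I,a}X)$. Where $X_{I,a}\le2$, we have $1\le Y\le5$ on the segment joining the two points $(g_{I_\pm,a},X_{I_\pm,a})$. By Taylor's formula, the mean of $E$ at the endpoints minus its value at the midpoint is then
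\[
\gtrsim\int_{-1}^1(1-|r|)\big(\dot g^2+(g_{I,a}+r\dot g)^2\dot X^2\big)\,dr\ge|V_{I,a}|^2 .
\]
Where $X_{I,a}>2$ we have $V_{I,a}=0$. Integration in $y$ gives \eqref{defect}.

The first bound in \eqref{jensen} is clear. For the second, note that $g^2Y^{p-2}$ is convex and homogeneous of degree $p$ in $(g,Y)$. Let $\omega=W^{1/p}+\epsilon$ with $\epsilon>0$. On each line of slope $a$, apply Jensen's inequality to $(g,Y)\av\omega_I/\omega$ with the probability measure $\omega\,dt/(|I|\av\omega_I)$ on $I$. Integrating over the lines, we get
\[
\cE(I,a)\le\av\omega_I^{p-1}\av{\omega^{1-p}W}_I\le\av\omega_I^p .
\]
Now let $\epsilon\to0$.
\end{proof}

\subsection{Stopping intervals}

Write $\alpha_I=\av{W^{1/p}}_I$. We define $\cJ\subset\cD$ recursively. It contains $[0,1)$, and together with $J$ it contains the maximal intervals $I\in\cD$ with $I\subset J$ and $\alpha_I>2\alpha_J$. The intervals $J\in\cJ$ have pairwise disjoint subsets of measure at least $|J|/2$. By the maximal theorem in $L^p$,
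\begin{equation}\label{sparse}
\sum_{J\in\cJ}\alpha_J^p|J|\lesssim\int_0^1W .
\end{equation}
Let $\cC_J$ consist of those $I\in\cD$ for which $J$ is the smallest member of $\cJ$ containing $I$. These collections partition $\cD$.

Fix $J\in\cJ$ and write $\cC=\cC_J$. If $\alpha_J=0$, then $g$ vanishes almost everywhere on $J\times\R$ and $\cC$ contributes nothing. Otherwise we multiply $g$ by $(4\alpha_J)^{-p/2}$ and leave $X$ unchanged. This multiplies $W$ by $(4\alpha_J)^{-p}$. Put $\nu(t)=\|g(t,\cdot)\|_\cH$ and $q=2/p>1$, and note that $\nu^2\le AW$. After the normalization, whenever $I$ is a member of $\cC$ or a half of one,
\begin{equation}\label{normal}
\av{W^{1/p}}_I\le1,\qquad\av{\nu^q}_I\le A,\qquad\av\nu_I\le A .
\end{equation}

Let $x\in I\in\cC$ and $I'\in\{I,I_+,I_-\}$. Then $\|g_{I',a}\|\le A$ and $\|\partial_ag_{I',a}(x,\cdot)\|_2\le A|I|$. Also $0\le X_{I',a}\le A$ and $|\partial_aX_{I',a}(x,\cdot)|\le A|I|$. The product rule therefore gives
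\begin{equation}\label{lip}
\|V_{I,a}(x,\cdot)-V_{I,a'}(x,\cdot)\|_2\lesssim A^3|a-a'||I| .
\end{equation}

\subsection{Selection of slopes}

For $I\in\cC$ let $\sigma(I,a)=\max(\|g_{I_+,a}\|,\|g_{I_-,a}\|)$.

\begin{lemma}\label{select}
There is $K_0=K_0(p)\ge1$ with the following property. For each $0<\epsilon\le1/A$ there is a finite set $\cT$ of pairs $T=(I_T,a_T)\in\cC\times\R$ such that
\[
\sum_{T\in\cT}|I_T|\le\epsilon^{-K_0}|J|,
\]
and such that whenever $\sigma(I,a)>\epsilon$, some $T\in\cT$ satisfies $I\subset I_T$ and $|a-a_T||I|\le\epsilon^{-K_0}$.
\end{lemma}

\begin{proof}
Let $R=(2A/\epsilon)^{1/(q-1)}$ and $D=128R^4\epsilon^{-4}$. Consider the pairs $(I,a)$ such that $I$ is a half of a member of $\cC$ and $\|g_{I,a}\|>\epsilon$. Say that $T$ covers $(I,a)$ if $I\subset I_T$ and $|a-a_T||I|\le D$. As long as some pair is not covered by those already chosen, choose such a pair with $|I|$ maximal. If $T$ is chosen before $T'$ and their intervals meet, then
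\begin{equation}\label{separated}
I_{T'}\subset I_T,\qquad|a_T-a_{T'}||I_{T'}|>D .
\end{equation}

Stop after any finite number of steps. Let $\Lambda$ be the maximum of $|J'|^{-1}\sum_{I_T\subset J'}|I_T|$ over dyadic $J'\subset J$, and fix $J'$ attaining it. We claim that $\Lambda\le8R^2\epsilon^{-2}$.

Let $\tilde g(t,y)=g(t,y)\one_{\nu(t)\le R}$, and define
\[
\psi_T(y)=\tilde g_{I_T,a_T}(0,y),\qquad\Psi_T(t,y)=\one_{I_T}(t)\,\psi_T(y-a_Tt).
\]
By \eqref{normal} we have $\av{\nu\one_{\nu>R}}_{I_T}\le AR^{1-q}=\epsilon/2$. Hence $\|\psi_T\|_2\ge\epsilon/2$, and clearly $\|\psi_T\|_\cH\le R$. Moreover
\[
\iint\tilde g\,\Psi_T=\iint\Psi_T^2=|I_T|\|\psi_T\|_2^2 .
\]
For $T$ and $T'$ as in \eqref{separated}, use Plancherel's theorem in $y$ and integrate in $t$ first:
\[
\Big|\iint\Psi_T\Psi_{T'}\Big|\le\frac2{|a_T-a_{T'}|}\int|\widehat\psi_T||\widehat\psi_{T'}|\frac{d\eta}{|\eta|}\le\frac{2R^2|I_{T'}|}D .
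\]
Put $\Sigma=\sum_{I_T\subset J'}|I_T|\|\psi_T\|_2^2$, so that $\Lambda|J'|\le4\epsilon^{-2}\Sigma$. By Cauchy--Schwarz,
\[
\Sigma^2\le R^2|J'|\,\Big\|\sum_{I_T\subset J'}\Psi_T\Big\|_2^2
\le R^2|J'|\Big(\Sigma+\frac{4R^2\Lambda^2|J'|}D\Big)\le R^2|J'|\Sigma+\frac{\Sigma^2}2 .
\]
Thus $\Sigma\le2R^2|J'|$, which proves the claim.

Since $|I_T|\ge2^{-N}$, the selection terminates, and at that point every pair is covered. Replace each $I_T$ by its parent. The lemma follows, because $R$ and $D$ are bounded by powers of $1/\epsilon$ that depend only on $p$.
\end{proof}

\subsection{Levels}

For $m\ge1$ let $\cT_m$ be the union of the sets given by Lemma \ref{select} for $\epsilon=A^{-1},\dots,A^{-m}$. Put $D_m=A^{(K_0+1)m}$. Then
\begin{equation}\label{count}
\sum_{T\in\cT_m}|I_T|\le D_m|J|,\qquad\log D_m\lesssim mL .
\end{equation}
Call $(I,a)\in\cC\times\R$ \emph{$m$-near} if some $T\in\cT_m$ satisfies $I\subset I_T$ and $|a-a_T||I|\le D_m$. No pair is $0$-near. The property of being $m$-near persists when $m$ increases and when $I$ is replaced by a subinterval.

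For $x\in J$, let $\cL_m(x)$ be the set of $I\in\cC$ containing $x$ such that $(I,u(x))$ is $m$-near but not $(m-1)$-near. This set consists of consecutive intervals $I_n(x)$. If it is nonempty, consideration of its longest member yields $T=T_m(x)\in\cT_m$ with
\begin{equation}\label{attach}
I\subset I_T\quad\text{and}\quad|u(x)-a_T||I|\le D_m\qquad\text{for all }I\in\cL_m(x).
\end{equation}
If $x\in I\in\cC$ and $I$ lies in no $\cL_m(x)$, then $\sigma(I,u(x))=0$, so $V_I(x,\cdot)=0$.

Finally let $\cC_1(a)=\cC$. For $m\ge2$ let
\[
\cC_m(a)=\{I\in\cC:\ \sigma(I',a)\le A^{1-m}\text{ for all }I'\in\cC\text{ with }I'\supset I\}.
\]

\begin{lemma}\label{levels}
Let $m\ge1$ and $a\in\R$.
\begin{enumerate}
\item[(i)] If $I\in\cL_m(x)$ and $|u(x)-a||I|\le1$, then $I\in\cC_m(a)$.
\item[(ii)] For every dyadic $J'\subset J$,
\[
\sum_{I\in\cC_m(a),\ I\subset J'}|I|\,\|V_{I,a}\|^2\lesssim A^{2-2m}|J'| .
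\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose not. Then $m\ge2$ and $\sigma(I',a)>A^{1-m}$ for some $I'\supset I$. Lemma \ref{select} gives $T\in\cT_{m-1}$ with $I\subset I_T$ and
\[
|u(x)-a_T||I|\le1+A^{K_0(m-1)}\le D_{m-1}.
\]
So $(I,u(x))$ is $(m-1)$-near, which is a contradiction.

(ii) With each of its members, $\cC_m(a)$ contains all larger dyadic subintervals of $J$. After applying \eqref{defect}, the sum therefore telescopes. It is at most $C\sum|I'|\cE(I',a)$, where $I'$ runs over pairwise disjoint subintervals of $J'$ that are halves of members of $\cC_m(a)$. For these, $\cE(I',a)\le A^{2-2m}$ by \eqref{jensen}, together with \eqref{normal} when $m=1$.
\end{proof}

\section{Proof of Proposition \ref{band}}\label{outline}

We need two estimates for the normalized function $g$ on a fixed $J\in\cJ$. For $x\in J$ put
\begin{align*}
F_m(x)&=\Big\|\sum_{I\in\cL_m(x)}r_I(x)\big(\chi(X_I)\Delta_Ig\big)(x,\cdot)\Big\|_2,\\
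G_m(x)&=\Big(\sum_{I\in\cL_m(x)}\|V_I(x,\cdot)\|_2^2\Big)^{1/2}.
\end{align*}

\begin{estimate}[One level]\label{onelevel}
For $m\ge1$,
\[
\av{F_m^4}_J^{1/4}+\av{G_m^4}_J^{1/4}\lesssim mLA^{1-m}.
\]
\end{estimate}

\begin{estimate}[Large Hessian]\label{rare}
There is $C_0=C_0(p)\ge10$ such that for $m\ge1$ and $\tau\ge C_0mL$,
\[
\int_J\int\one_{Q_X<1}\sum_{I\in\cL_m(x)}\one_{b(X_I)>\tau}|V_I|^2\,dy\,dx\lesssim e^{-\tau/8}|J| .
\]
\end{estimate}

We now deduce the proposition from these estimates.

\subsection{Proof of \eqref{bandS}}

For the original function $g$, let $F^J(x)$ be the $L^2(dy)$ norm of the part of the sum in \eqref{bandS} with $I\in\cC_J$. Summing Estimate \ref{onelevel} over $m$ and undoing the normalization gives $\av{(F^J)^4}_J^{1/4}\lesssim L\alpha_J^{p/2}$. For $0\le\phi\in L^2[0,1)$ we then have
\[
\int\phi\sum_{J\in\cJ}F^J\lesssim L\sum_{J\in\cJ}\alpha_J^{p/2}\av{\phi^{4/3}}_J^{3/4}|J|\lesssim L\Big(\int_0^1W\Big)^{1/2}\|\phi\|_2 .
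\]
The last step uses Cauchy--Schwarz, \eqref{sparse}, and the bound $\sum_J\av{\phi^{4/3}}_J^{3/2}|J|\lesssim\|\phi\|_2^2$. That bound follows, like \eqref{sparse}, from the maximal theorem, now in $L^{3/2}$. This proves \eqref{bandS}.

\subsection{Proof of \eqref{bandM}}

On $\{Q_X<1\}$ we have $X_N<1$ by \eqref{barrier}, and so $g_N^2\le2E(g_N,X_N)$. By \eqref{jensen}, the integral in $y$ of the right side is at most $2\av W_{I_N(x)}$. Hence the term $g_N^2$ contributes at most $2\int W$.

For the other terms, fix $J$ and normalize $g$. When $I\in\cL_m(x)$ we use
\[
(1+b(X_I))^6\lesssim(mL)^6+\sum_{\tau\in\{2^iC_0mL:\ i\ge0\}}\tau^6\,\one_{b(X_I)>\tau}.
\]
By Estimates \ref{onelevel} and \ref{rare}, the intervals of $\cC_J$ contribute
\[
\lesssim|J|\sum_{m\ge1}\Big((mL)^8A^{2-2m}+\sum_{\tau\in\{2^iC_0mL:\ i\ge0\}}\tau^6e^{-\tau/8}\Big)\lesssim L^8|J| .
\]
For the original $g$ this bound becomes $L^8\alpha_J^p|J|$, and \eqref{sparse} completes the proof.

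\section{Proofs of Estimates \ref{onelevel} and \ref{rare}}\label{proofs}

\subsection{Proof of Estimate \ref{onelevel}}

Both $F_m(x)$ and $G_m(x)$ have the form
\[
\Big\|\sum_{I\in\cL_m(x)}r_I(x)\,U_{I,u(x)}(x,\cdot)\Big\|_2 .
\]
For $F_m$, the function $U_{I,a}$ is the first component of $V_{I,a}$. For $G_m$, it is $V_{I,a}\otimes\delta_I$, where $(\delta_I)$ is the standard basis of $\ell^2(\cC)$. In both cases \eqref{lip} and Lemma \ref{levels}(ii) hold with $U$ in place of $V$.

Let $k=\lceil\log_2(D_mA^{m+3})\rceil\lesssim mL$. Lemma \ref{levels} with $a=u(x)$ shows that each single term has norm $\lesssim A^{1-m}$. So the $k$ longest intervals of $\cL_m(x)$ contribute $\lesssim mLA^{1-m}$.

Let $T=T_m(x)$. By \eqref{attach}, the remaining intervals satisfy $|u(x)-a_T||I|\le A^{-m-3}$, and these numbers decrease geometrically. By \eqref{lip}, replacing $u(x)$ by $a_T$ in the remaining terms causes a total error $\lesssim A^{-m}$. By Lemma \ref{levels}(i), the remaining intervals belong to $\cC_m(a_T)$. They are also consecutive. Hence, after a translation in $y$ by $a_Tx$, the new sum is the difference of two terms of the sequence
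\[
Y_{T,n}(x)=\sum_{\substack{I\in\cC_m(a_T),\ I\subset I_T\\|I|>2^{-n}}}r_I(x)\,U_{I,a_T}(0,\cdot).
\]
Its norm is thus at most $2Y^*(x)$, where $Y^*=\max_{T\in\cT_m}\max_n\|Y_{T,n}\|_2$.

For fixed $T$, the sequence $Y_{T,n}$ does not involve $u$. It is a dyadic martingale on $I_T$ with values in a Hilbert space, and by Lemma \ref{levels}(ii) its BMO norm is $\lesssim A^{1-m}$. The John--Nirenberg inequality for its maximal function, summed over $T$ by \eqref{count}, gives
\[
|\{Y^*>\lambda A^{1-m}\}|\lesssim D_me^{-c\lambda}|J|\qquad(\lambda>0).
\]
Therefore $\av{(Y^*)^4}_J^{1/4}\lesssim A^{1-m}\log D_m\lesssim mLA^{1-m}$. \qed

\subsection{Proof of Estimate \ref{rare}}

Let $b_\tau$ agree with $b$ where $b\le\tau$, and continue it by its tangent line beyond that point. Then $b_\tau$ is convex and increasing, and $b_\tau'\le\min(b',(1+\tau)^2)$ by \eqref{bder}. We begin with a lemma about a single line.

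\begin{lemma}\label{line}
Let $\tau\ge10$, let $\phi\colon[0,1)\to[0,A]$ be measurable, and put $\xi_n(x)=b_\tau(\av\phi_{I_n(x)})$. For $I\in\cD$, let $B_I$ be the set of $x\in I$ for which there is $n\le N$ with
\[
I_n(x)\subset I,\qquad\xi_n\ge\tau/2,\qquad\xi_N\le2,\qquad\sum_{n\le j<N}(\xi_{j+1}-\xi_j)^2\le4 .
\]
Then $B_{I'}\subset B_I$ for $I'\subset I$, and $|B_I|\le\theta|I|$ with $\theta=CA\tau e^{-\tau/4}$.
\end{lemma}

\begin{proof}
The inclusion is clear. Regard $I$ as a probability space, with time starting at the scale of $I$. We first check that
\[
\Gamma_n=\exp\Big(-\xi_n-\sum_{j<n}(\xi_{j+1}-\xi_j)^2\Big)
\]
is a supermartingale. At each step $\xi$ has two equally likely increments $d\le d'$, and $d+d'\ge0$ by convexity of $b_\tau$. If $d\ge0$ there is nothing to prove. If $d<0$, then $d'\ge|d|$ and
\[
\tfrac12\big(e^{-d-d^2}+e^{-d'-d'^2}\big)\le e^{-d^2}\cosh d\le1 .
\]

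Let $\rho_1<\rho_2<\dots$ be the stopping times at which $\xi$ completes its successive downcrossings of $[\tau/4,\tau/2]$. These are downcrossings, by the $[0,A]$-valued martingale $\av\phi_{I_n(x)}$, of a fixed interval of length at least $\tau/(4(1+\tau)^2)$. Doob's inequality gives $\sum_i\mathbb P(\rho_i\le N)\lesssim A\tau$.

Let $x\in B_I$, with $n$ as in the definition. The first time after $n$ at which $\xi\le\tau/4$ is some $\rho_i\le N$. The increments after time $n$ have size at most $2$, so $\xi_{\rho_i}\ge\tau/4-2$. Consequently $\Gamma_N/\Gamma_{\rho_i}\ge e^{\tau/4-8}$. By optional stopping and Markov's inequality, this event has probability at most $e^{8-\tau/4}\,\mathbb P(\rho_i\le N)$. Summing over $i$ proves the lemma.
\end{proof}

For a slope $a$, apply Lemma \ref{line} to the restriction of $X$ to each line of slope $a$, parametrized by its first coordinate. Let $B^a_I\subset I\times\R$ be the union of the resulting sets. Below we use that $D_m\ge A$ and $\tau\ge C_0mL$, so that for large $C_0$ any fixed power of $\tau AD_m$ is at most $e^{\tau/100}$.

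\emph{Step 1: changing the slope.} Suppose that $Q_X(x,y)<1$, that $I=I_n(x)\in\cL_m(x)$, and that $b(X_n(x,y))>\tau$. Let $a=a_T$ with $T=T_m(x)$. We claim that $(x,y)\in B^a_I$.

Put $\zeta_j=b_\tau(X_j(x,y))$ and $\xi_j=b_\tau(X_{I_j(x),a}(x,y))$. Then
\[
\zeta_n>\tau,\qquad\zeta_N\le1,\qquad\sum_{j<N}(\zeta_{j+1}-\zeta_j)^2\le1 .
\]
It follows that $n'=n+\lfloor\tau/4\rfloor\le N$ and $\zeta_{n'}\ge3\tau/4$. By \eqref{attach} and $|\partial_yX|\le A$,
\[
\sum_{j=n'}^N|\xi_j-\zeta_j|\le2(1+\tau)^2AD_m2^{-\lfloor\tau/4\rfloor}\le\tfrac12 .
\]
Hence $\xi$ satisfies the conditions of Lemma \ref{line} at time $n'$, which proves the claim.

\emph{Step 2: a pointwise bound.} Let
\[
g^\sharp(t,y)=\sup_{|z-y|\le D_m}\big(|g(t,z)|+|\partial_zg(t,z)|\big).
\]
The Sobolev inequality on unit intervals gives $\|g^\sharp(t,\cdot)\|_2\lesssim D_m^{1/2}\nu(t)$. Let $T$ and $a$ be as in Step 1. For $I\in\cL_m(x)$, \eqref{attach} shows that at the point $(x,y)$,
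\[
|g_I|\le g^\sharp_{I,a},\qquad|\Delta_Ig-\Delta_{I,a}g|\le|u(x)-a||I|\,g^\sharp_{I,a}.
\]
Moreover $\sum_{I\in\cL_m(x)}(|u(x)-a||I|)^2\le2D_m^2$. Since $b'\ge1$, we also have $\sum_{I\in\cL_m(x)}|\Delta_IX|^2\le Q_X$. Write $\cC^T=\{I\in\cC:I\subset I_T\}$. By Step 1, the integrand in Estimate \ref{rare} is at most a constant times
\begin{equation}\label{pointwise}
\sum_{I\in\cC^T}\one_{B^a_I}|\Delta_{I,a}g|^2+D_m^2\max_{I\in\cC^T}\one_{B^a_I}\,(g^\sharp_{I,a})^2 .
\end{equation}
The function $u$ enters here only through the choice of $T$. We may therefore integrate \eqref{pointwise} for each fixed $T\in\cT_m$, with $a=a_T$, and then sum over $T$.

\emph{Step 3: integration along lines.} Let $\cP$ be the set of halves of members of $\cC^T$ that do not belong to $\cC^T$. It is a partition of $I_T$. Fix a line of slope $a$. By Lemma \ref{line} and Bessel's inequality, the integral of the first term of \eqref{pointwise} along this line is at most
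\[
\theta\sum_{I\in\cC^T}|I||\Delta_{I,a}g|^2\le\theta\sum_{I\in\cP}|I|\,g_{I,a}^2\le\theta\sum_{I\in\cP}|I|(g^\sharp_{I,a})^2 .
\]
For the second term, the set where $\max_I\one_{B_I}g^\sharp_{I,a}>\lambda$ is covered by the sets $B_I$ attached to the maximal $I\in\cC^T$ with $g^\sharp_{I,a}>\lambda$. Its measure is thus at most $\theta$ times that of the set where $\max_I\one_Ig^\sharp_{I,a}>\lambda$. Applying the dyadic maximal theorem to $\sum_{I\in\cP}g^\sharp_{I,a}\one_I$, we obtain
\[
\int\max_{I\in\cC^T}\one_{B_I}(g^\sharp_{I,a})^2\,dx\le4\theta\sum_{I\in\cP}|I|(g^\sharp_{I,a})^2 .
\]

Now integrate over all lines of slope $a$. For $I\in\cP$, \eqref{normal} gives $\|g^\sharp_{I,a}\|\lesssim D_m^{1/2}A$. So the integral of \eqref{pointwise} is $\lesssim\theta D_m^3A^2|I_T|$. By \eqref{count}, the sum over $T\in\cT_m$ is
\[
\lesssim\tau e^{-\tau/4}D_m^4A^3|J|\le e^{-\tau/8}|J| .
\]
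This proves Estimate \ref{rare}, and with it Theorems \ref{main} and \ref{maximal}. \qed

\begin{thebibliography}{CSWW}

\bibitem[B1]{B1} M. Bateman, \emph{$L^p$ estimates for maximal averages along one-variable vector fields in $\R^2$}, Proc. Amer. Math. Soc. 137 (2009), 955--963.

\bibitem[B2]{B2} M. Bateman, \emph{Single annulus $L^p$ estimates for Hilbert transforms along vector fields}, Rev. Mat. Iberoam. 29 (2013), 1021--1069.

\bibitem[B3]{B3} M. Bateman, \emph{Maximal averages along a planar vector field depending on one variable}, arXiv:1104.2859.

\bibitem[BT]{BT} M. Bateman and C. Thiele, \emph{$L^p$ estimates for the Hilbert transforms along a one-variable vector field}, Anal. PDE 6 (2013), 1577--1600.

\bibitem[CSWW]{CSWW} A. Carbery, A. Seeger, S. Wainger and J. Wright, \emph{Classes of singular integral operators along variable lines}, J. Geom. Anal. 9 (1999), 583--605.

\bibitem[C]{C} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

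\bibitem[CWW]{CWW} S.-Y. A. Chang, J. M. Wilson and T. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. 60 (1985), 217--246.

\bibitem[DD]{DD} C. Demeter and F. Di Plinio, \emph{Logarithmic $L^p$ bounds for maximal directional singular integrals in the plane}, arXiv:1203.6624.

\bibitem[DGTZ]{DGTZ} F. Di Plinio, S. Guo, C. Thiele and P. Zorin-Kranich, \emph{Square functions for bi-Lipschitz maps and directional operators}, arXiv:1706.07111.

\bibitem[DP]{DP} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.

\bibitem[G]{G} S. Guo, \emph{Hilbert transform along measurable vector fields constant on Lipschitz curves: $L^p$ boundedness}, arXiv:1409.3010.

\bibitem[GHLR]{GHLR} S. Guo, J. Hickman, V. Lie and J. Roos, \emph{Maximal operators and Hilbert transforms along variable non-flat homogeneous curves}, arXiv:1610.05203.

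\bibitem[LL1]{LL1} M. Lacey and X. Li, \emph{Maximal theorems for the directional Hilbert transform on the plane}, Trans. Amer. Math. Soc. 358 (2006), 4099--4117.

\bibitem[LL2]{LL2} M. Lacey and X. Li, \emph{On a conjecture of E. M. Stein on the Hilbert transform on vector fields}, Mem. Amer. Math. Soc. 205 (2010), no. 965.

\bibitem[LT]{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. 7 (2000), 361--370.

\bibitem[LO]{LO} R. Lata{\l}a and K. Oleszkiewicz, \emph{Between Sobolev and Poincar\'e}, Lecture Notes in Math. 1745, Springer, 2000, 147--168.

\bibitem[O]{O} OpenAI, \emph{A uniform Hilbert transform estimate for Lipschitz directions}, preprint, September 2026, github.com/openai/math.

\bibitem[P]{P} S. Petermichl, \emph{Dyadic shifts and a logarithmic estimate for Hankel operators with matrix symbol}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 455--460.

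\bibitem[S]{S} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem[SW]{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\end{thebibliography}

\end{document}
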